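\documentclass[10pt,a4paper,leqno]{article}
\usepackage[utf8]{inputenc}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\F}{\mathsf{F}}
\newcommand{\B}{\mathsf{B}}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\bk}{\mathbf{k}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\bo}{\mathrm{bo}}
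\newcommand{\sm}{\sqrt{\mu}\,}

\title{Full justification of internal wave models of any order\\ under the sharp Kelvin--Helmholtz criterion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the shallow water limit for two layers of immiscible fluids between a flat bottom and a rigid lid, for waves of large amplitude and in any horizontal dimension. For every $N\ge2$ we construct a Hamiltonian Green--Naghdi type model of precision $\mu^N$. It is well-posed in the whole hyperbolicity domain of the shallow water system, with or without surface tension. We then prove that the full Euler system with surface tension has solutions on a time interval independent of $\mu$, which stay within $O(\mu^Nt)$ of those of the model. The stability condition that we need is Kelvin's linear criterion, written at each point for the local depths and velocities. This condition is optimal: if it is strictly violated at a single point, then uniform stability fails, whatever loss of derivatives is allowed.
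\end{abstract}

\section{Introduction}

\subsection{Presentation of the problem}

Two layers of ideal, incompressible fluid in irrotational motion lie between a flat bottom and a rigid lid, with the lighter fluid on top. The motion of their interface is governed by the \emph{full Euler system}, which depends on the parameters
\[
\mu=\frac{d_1^2}{\lambda^2},\qquad \epsilon=\frac a{d_1},\qquad \delta=\frac{d_1}{d_2},\qquad \gamma=\frac{\rho_1}{\rho_2},\qquad \bo=\frac{g_0(\rho_2-\rho_1)d_1^2}{\sigma}.
\]
Here $d_i$ and $\rho_i$ are the depth and density of the upper ($i=1$) and lower ($i=2$) layer, and $a$, $\lambda$ are the amplitude and length of the wave. The acceleration of gravity is $g_0$ and the interfacial tension is $\sigma$. A model for $\mu\ll1$ is \emph{fully justified} if both the model and the full Euler system have solutions on the relevant time scale, and if these solutions remain close. The obstacle is the Kelvin--Helmholtz instability, which makes the full Euler system ill-posed in Sobolev spaces when $\sigma=0$ \cite{ITT,KL}.

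Duch\^ene, Israwi and Talhouk \cite{DIT15} fully justified a one-dimensional model with error $O(\mu^2t)$ in the Camassa--Holm regime $\epsilon=O(\sm)$. Topography was added in \cite{ILT}. The models of \cite{DIT16} have the same precision and allow $\epsilon\sim1$, under conditions that limit the shear. Duch\^ene and Iguchi \cite{DI1,DI2} reached arbitrary precision with the Kakinuma model. Its stability domain shrinks as the order grows, and their error estimate assumes that a uniformly bounded Euler solution exists. The largest domain one can hope for, for a model, is the hyperbolicity domain of the shallow water system, found in \cite{GLS,BR}.

In \cite{DIT15,DIT16} the Euler solution is supplied by the theorem of Lannes \cite{L13}. His criterion compares the jump of the vertical pressure gradient with the fourth power of the supremum of the shear, multiplied by a constant that depends on the whole interface. It is a sufficient condition. For flat interfaces and constant shear, the exact linear threshold goes back to Kelvin and is analysed in \cite{LM}; unstable manifolds of steady flows are constructed, for fixed parameters, in \cite{SZ}. To our knowledge, the exact threshold for the nonlinear shallow water limit was not known.

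\medskip
\emph{We show that this threshold is the linear one, taken pointwise. Below it, we obtain a full justification at every order $\mu^N$, for waves of large amplitude, and the existence of the Euler solution is part of the conclusion. Above it, uniform stability is false.}
\medskip

The main step is the following. We show that the criterion implies the coercivity of the Hessian of the Hamiltonian, once a localized momentum $\int\zeta\,\bc\cdot v$ has been subtracted. It is not obvious that one velocity $\bc(x)$ can serve for all wavenumbers without any loss in the criterion. This comes from a convexity argument (Lemma~\ref{L.profile}), and no symbolic calculus is needed for the energy estimates.

Several tools are borrowed. An intermediate transport velocity is used for the shallow water and Kakinuma systems in \cite{BR,DI1}. Energies that contain time derivatives are used in \cite{RT,L13}. Smoothing multipliers are inserted in a Hamiltonian in \cite{DIT16,DM}. The expansion in Section~\ref{S.expansion} is the classical one of Boussinesq and Rayleigh (see \cite{Lbook}), and the nested frequency cut-offs in Section~\ref{S.optimal} follow Mizohata \cite{Miz}.

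\subsection{Organization of the paper}

Section~\ref{S.Euler} recalls the full Euler system and introduces the stability conditions. The results are stated in Section~\ref{S.main}. The model is built in Section~\ref{S.model}. Sections~\ref{S.prelim} and~\ref{S.linear} study the Hessians of the two Hamiltonians. Existence and stability are proved in Section~\ref{S.existence}, and convergence and optimality in Section~\ref{S.justif}. Appendix~\ref{S.app} contains a lemma on holomorphic maps.

\paragraph{Notations.}
The horizontal variable is $x\in\RR^d$, $d\geq1$, and $D=-\ii\nabla$. We set $m_0=\lfloor d/2\rfloor+2$ and $m=d+6$, so that $H^{m_0}\subset W^{1,\infty}$ and $2m_0+2\le m$. A \emph{gradient} is a curl-free vector field, and $\PP$ is the orthogonal projector onto gradients. We denote by $\bH^s$ the space of pairs $U=(\zeta,v)\in H^s\times (H^s)^d$ with $v$ a gradient, and by $|U|_s$ its norm. We put $|f|_{H^s_\mu}=|(1+\sm|D|)^sf|_{L^2}$. The $L^2$ pairing $(\cdot,\cdot)$ is extended bilinearly to complex functions, and it identifies the differential $\dd\cH(U)$ of a functional with a pair of functions. Regularity indices are integers, except for $H_\mu^{\pm1/2}$.

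We fix $N\ge2$, $M\ge1$ and $0<\kappa\le1/M$. Constants may depend on $d,N,M,\kappa$ and on the regularity indices, but not on the physical parameters.

\section{The full Euler system}\label{S.Euler}

We use the dimensionless variables of \cite{DIT15}, except that we do not divide the unknowns by $\epsilon$. Thus $\epsilon$ appears only as the size of the data. The parameters range over the shallow water regime
\begin{equation}\label{regime}
0<\mu\le1,\qquad 0<\epsilon\le1,\qquad M^{-1}\le\delta\le M,\qquad 0\le\gamma<1,\qquad M^{-1}\le\bo\le\infty .
\end{equation}
Set $g=\gamma+\delta$. The layers are $\Omega_1=\{\zeta<z<1\}$ and $\Omega_2=\{-1/\delta<z<\zeta\}$, with depths $h_1=1-\zeta$ and $h_2=1/\delta+\zeta$. If $\phi_1,\phi_2$ are the velocity potentials, the unknown is $U=(\zeta,v)$, where $v=\nabla\big((\phi_2-\gamma\phi_1)|_{z=\zeta}\big)$. With $\nabla^\mu=(\nabla,\mu^{-1/2}\partial_z)$, the kinetic energy is
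\[
\cK(U)=\min\Big\{\frac\gamma2\int_{\Omega_1}|\nabla^\mu\phi_1|^2+\frac12\int_{\Omega_2}|\nabla^\mu\phi_2|^2\ :\ \nabla\big((\phi_2-\gamma\phi_1)|_{z=\zeta}\big)=v\Big\},
\]
and the total energy is
\[
\cH(U)=\cK(U)+g\int_{\RR^d}\Big(\frac{\zeta^2}2+\frac{\sqrt{1+\mu|\nabla\zeta|^2}-1}{\bo}\Big).
\]
The full Euler system has the Hamiltonian form \cite{BB} (see also \cite[\S1.2]{L13} and \cite[\S2.1]{DIT16})
\begin{equation}\label{Euler}
\partial_tU=J\,\dd\cH(U),\qquad J(f,F)=-(\nabla\cdot F,\nabla f).
\end{equation}

The \emph{hydrostatic velocities} of a state $U$ are the gradients $u_1,u_2\in L^2$ such that
\[
u_2-\gamma u_1=v,\qquad \nabla\cdot(h_1u_1+h_2u_2)=0 .
\]
If $d=1$, then $u_2-u_1=(1+1/\delta)\,v/(h_1+\gamma h_2)$. For $k\ge0$ we define, by continuity at $k=0$,
\begin{equation}\label{Gamma}
\Gamma(x,k)=\frac{\gamma\,k\,|u_2-u_1|^2}{\tanh(kh_1)+\gamma\tanh(kh_2)}
=\min_{\bc}\Big(\gamma|u_1-\bc|^2k\coth(kh_1)+|u_2-\bc|^2k\coth(kh_2)\Big).
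\end{equation}
The minimum is attained on the segment $[u_1,u_2]$. We shall use three conditions, each required for all $x\in\RR^d$:
\begin{gather}
h_1\ge\kappa,\qquad h_2\ge\kappa;\tag{H1}\label{H1}\\
\Gamma(x,0)=\frac{\gamma|u_2-u_1|^2}{h_1+\gamma h_2}\le g-\kappa;\tag{H2}\label{H2}\\
\Gamma(x,k)\le(g-\kappa)\Big(1+\frac{k^2}{\bo}\Big)\quad\text{for all }k\ge0.\tag{H3}\label{H3}
\end{gather}
The set defined by \eqref{H1} is convex and contains $0$. Condition \eqref{H2} is the hyperbolicity of the shallow water system \cite{GLS,BR}.

Condition \eqref{H3} is Kelvin's criterion. To see this, freeze $h_i,u_i$ at $x$, and consider a perturbation with wave vector $\bk/\sm$ in the time variable $\tau=t/\sm$. With $T_i=|\bk|\tanh(|\bk|h_i)$, the linearized equations are
\begin{equation}\label{frozen}
\left\{\begin{aligned}
&\partial_\tau\eta=T_2\omega_2-\ii\bk\cdot u_2\,\eta=-T_1\omega_1-\ii\bk\cdot u_1\,\eta,\qquad \omega=\omega_2-\gamma\omega_1,\\
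&\partial_\tau\omega=-g(1+|\bk|^2/\bo)\eta-\ii\bk\cdot(u_2\omega_2-\gamma u_1\omega_1).
\end{aligned}\right.
\end{equation}
The first line determines $\omega_1,\omega_2$ from $(\eta,\omega)$. So \eqref{frozen} reads $\partial_\tau(\eta,\omega)=A_\bk(x)(\eta,\omega)$ for a $2\times2$ matrix $A_\bk(x)$. Its eigenvalues are the numbers $-\ii\Omega$ such that
\[
\gamma(\Omega-\bk\cdot u_1)^2/T_1+(\Omega-\bk\cdot u_2)^2/T_2=g(1+|\bk|^2/\bo).
\]
For $\bk$ parallel to $u_2-u_1$, one of them has positive real part exactly when $\Gamma(x,|\bk|)>g(1+|\bk|^2/\bo)$.

\section{Main results}\label{S.main}

The model of order $N$ is
\begin{equation}\label{model}
\partial_tU=J\,\dd\cH_N(U),
\end{equation}
where $\cH_N$ is defined in Section~\ref{S.new} by means of the operator $\F=\big(1+(\mu\Delta^2)^{N-1}\big)^{-1}$. For $N=2$ it reads
\[
\left\{\begin{aligned}
&\partial_t\zeta+\nabla\cdot f_2=0,\qquad \nabla\cdot(f_1+f_2)=0,\qquad v=V_2-\gamma V_1,\\
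&\partial_tv+\nabla(g\zeta+e_2-\gamma e_1)=\frac{g\mu}{\bo}\nabla\F\nabla\cdot\frac{\nabla\F\zeta}{\sqrt{1+\mu|\nabla\F\zeta|^2}},
\end{aligned}\right.
\]
where $V_1,V_2$ are gradients and
\[
f_i=h_iV_i+\tfrac\mu3\F\nabla\big((\F h_i)^3\nabla\cdot\F V_i\big),\qquad e_i=\tfrac12|V_i|^2-\tfrac\mu2\F\big((\F h_i)^2(\nabla\cdot\F V_i)^2\big).
\]

In the next four theorems, $s\ge s_0:=6d+55$ is given. Each theorem asserts that there are an integer $n$ and constants $\mu_0,T,C>0$ such that its conclusion holds for all parameters in \eqref{regime} with $\mu\le\mu_0$. A \emph{solution in $\bH^s$} is bounded in $\bH^s$, continuous in $\bH^{s-1}$, and has depths bounded away from zero.

\begin{Theorem}[Consistency]\label{T.cons}
If $U$ satisfies \eqref{H1} and $|U|_n\le M\epsilon$, then
\[
|J\,\dd\cH(U)-J\,\dd\cH_N(U)|_s\le C\epsilon\mu^N .
\]
\end{Theorem}

\begin{Theorem}[Well-posedness of the model]\label{T.model}
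Let $U^0$ satisfy \eqref{H1}, \eqref{H2} and $|U^0|_s\le M\epsilon$. Then \eqref{model} has a unique solution $U_N$ in $\bH^s$ on $[0,T/\epsilon]$ with data $U^0$. It satisfies $|U_N(t)|_s\le C\epsilon$, and \eqref{H1}, \eqref{H2} with $\kappa/2$. Two such solutions satisfy
\[
|U_N(t)-\tilde U_N(t)|_{s-d-9}\le C|U^0-\tilde U^0|_{s-d-9}.
\]
\end{Theorem}

The stability domain does not depend on $N$, and $\bo=\infty$ is allowed. For the full Euler system we put $\beta=1+\bo^{1/4}$.

\begin{Theorem}[Existence and stability for the full Euler system]\label{T.Euler}
Assume $\beta\epsilon\le M$. Let $U^0$ satisfy \eqref{H1}, \eqref{H3} and $|U^0|_n\le M\epsilon$. Then \eqref{Euler} has a unique solution $U$ in $\bH^s$ on $[0,T/(\beta\epsilon)]$ with data $U^0$. It satisfies $|U(t)|_s\le C\epsilon$, and \eqref{H1}, \eqref{H3} with $\kappa/2$. Two such solutions satisfy
\[
|U(t)-\tilde U(t)|_s\le C|U^0-\tilde U^0|_n .
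\]
\end{Theorem}

\begin{Theorem}[Convergence]\label{T.conv}
In each of the following cases, \eqref{Euler} and \eqref{model} have solutions $U$ and $U_N$ on $[0,T_*]$ with the same initial data, and
\begin{equation}\label{error}
|U(t)-U_N(t)|_s\le C\,\epsilon\,\mu^N\,t,\qquad 0\le t\le T_* .
\end{equation}
\begin{enumerate}
\item[(i)] The hypotheses of Theorem~\ref{T.Euler} hold, and $T_*=T/(\beta\epsilon)$.
\item[(ii)] One has $\beta\epsilon\le M$ and $T_*\le M\min\big((\beta\epsilon)^{-1},\mu^{1-N}\big)$. A solution $U_N$ of the model is given on $[0,T_*]$, and it satisfies \eqref{H1}, \eqref{H3} and $|U_N|_n\le M\epsilon$ there.
\item[(iii)] One has $\bo\le\infty$ and $T_*\le T/\epsilon$. A solution $U$ of \eqref{Euler} is given on $[0,T_*]$, it satisfies \eqref{H1} and $|U|_n\le M\epsilon$ there, and $U(0)$ satisfies \eqref{H2}.
\end{enumerate}
\end{Theorem}

In the variables of \cite{DIT15}, which are divided by $\epsilon$, the error is $C\mu^Nt$. By (ii), the Euler solution exists and follows the model for as long as the model stays smooth and satisfies the criterion. Case (iii) is the counterpart of the conditional theorem of \cite{DI2}, on the whole hyperbolicity domain.

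We turn to optimality. Here $\delta$, $\gamma$ and $\bo\in(0,\infty]$ are fixed, and $U^0\in\bigcap_s\bH^s$ satisfies \eqref{H1}.

\begin{Definition}\label{D.stable}
The data $U^0$ are \emph{uniformly stable} if, for small $\mu$, there are solutions $U^\mu$ of \eqref{Euler} on $[0,\mu^{1/4}]$ with data $U^0$ and with the following properties.
\begin{enumerate}
\item[(a)] $\limsup_{\mu\to0}\sup_t|U^\mu(t)|_s<\infty$ for every $s$.
\item[(b)] There are $n$ and $C$ such that, for small $\mu$ and $|V|_n\le1/C$, the data $U^0+V$ give rise to a solution $U^\mu_V$ with $\sup_t|U^\mu_V(t)-U^\mu(t)|_m\le C|V|_n$.
\end{enumerate}
\end{Definition}

\begin{Theorem}[Optimality of the criterion]\label{T.sharp}
If $\bo<\infty$ and $\Gamma(x,k)<g(1+k^2/\bo)$ for all $(x,k)$, then $U^0$ is uniformly stable. If $\bo\le\infty$ and $\Gamma(x,k)>g(1+k^2/\bo)$ for some $(x,k)$, then $U^0$ is not uniformly stable.
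\end{Theorem}

\begin{Remark}
If $\bo\le3/(1+1/\delta)^2$, then \eqref{H3} is equivalent to \eqref{H2}. This follows from \eqref{Gamma} and $y\coth y\le1+y^2/3$. The full justification then holds in the entire hyperbolicity domain. At the other extreme, if $\bo=\infty$ and $\gamma>0$, no data with nonzero shear are uniformly stable.
\end{Remark}

\begin{Remark}[Limitations]
Taking $k=\sqrt\bo$ in \eqref{H3} gives $\gamma|u_2-u_1|^2\sqrt\bo\le4g$. So $\beta\epsilon\lesssim1$ follows from the criterion when $\gamma$ is bounded below and the shear has size $\epsilon$. It is an extra restriction as $\gamma\to0$, a limit that \cite{L13} covers. Our time scale is $1/\epsilon$ for bounded $\bo$, but it is shorter as $\bo\to\infty$. In that range \cite[Theorem~6]{L13} reaches $1/\epsilon$ under a stronger criterion, and we do not recover this. The case of equality in the criterion is left open, and the regularity indices are not optimized.
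\end{Remark}

\section{Construction of the model}\label{S.model}

\subsection{The kinetic energy on a fixed strip}

Let $\cS=\RR^d\times(0,1)$, with variables $(x,y)$, and denote traces on $y=1$ by $\sharp$. A \emph{potential field} is a pair $(p,q)\in L^2(\cS)^{d+1}$ such that $p$ is a gradient in $x$ and $\partial_yp=\sm\nabla q$. In other words, $(p,q)=(\nabla\theta,\mu^{-1/2}\partial_y\theta)$ for some $\theta$. Integrating $\partial_y(y|\hat p|^2)$ and $\partial_y(\Psi\cdot p)$ gives $|p^\sharp|_{H_\mu^{-1/2}}\le C|(p,q)|_{L^2}$ and
\begin{equation}\label{null}
\int_\cS\big(\partial_y\Psi\cdot p-\sm(\nabla\cdot\Psi)\,q\big)=\int_{\RR^d}\Psi^\sharp\cdot p^\sharp\qquad\text{if }\Psi\in H^1(\cS)^d,\ \Psi|_{y=0}=0 .
\end{equation}
Let $\cV(v)$ be the set of pairs $\Theta=(\Theta_1,\Theta_2)$ of potential fields $\Theta_i=(p_i,q_i)$ such that $p_2^\sharp-\sqrt\gamma\,p_1^\sharp=v$. It contains the field $\mathsf Ev$ defined by $\Theta_1=0$ and
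\[
p_2=\frac{\cosh(y\sm|D|)}{\cosh(\sm|D|)}v,\qquad q_2=-\frac{\sinh(y\sm|D|)}{|D|\cosh(\sm|D|)}\nabla\cdot v .
\]
By Plancherel's identity, $|\mathsf Ev|_{L^2}\le C|v|_{H_\mu^{-1/2}}$.

Let $\Sigma_1,\Sigma_2$ be Lipschitz functions with $\Sigma_i|_{y=0}=0$, $\Sigma_i^\sharp=h_i$ and $\inf\partial_y\Sigma_i>0$. Parametrize the layers by $z=1-\Sigma_1$ and $z=-1/\delta+\Sigma_2$, and take $\theta_1=\sqrt\gamma\,\phi_1$, $\theta_2=\phi_2$. Whatever the choice of $\Sigma_i$,
\begin{equation}\label{Kstrip}
\begin{gathered}
\cK(U)=\min_{\Theta\in\cV(v)}\sum_i\int_\cS f(\partial_y\Sigma_i,\sm\nabla\Sigma_i,p_i,q_i),\\
f(a,b,p,q)=\frac12\Big(a|p|^2-2q\,b\cdot p+\frac{1+|b|^2}aq^2\Big).
\end{gathered}
\end{equation}
For $\Sigma_i=yh_i$ the functional is $\frac12(\cA\Theta,\Theta)$. Here $\cA=\mathrm{diag}(\cA_1,\cA_2)$ and, with $b_i=y\sm\nabla h_i$,
\[
\cA_i(p,q)=\big(h_ip-b_iq,\ -b_i\cdot p+(1+b_i\cdot b_i)q/h_i\big).
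\]
We denote the minimizer by $\Theta$. We set $\tilde u_1=\sqrt\gamma\,u_1$, $\tilde u_2=u_2$ and $\Theta^0_i=(\tilde u_i,0)$.

\begin{Lemma}\label{L.ell}
Let $\zeta_0$ satisfy \eqref{H1} and $|\zeta_0|_{H^m}\le A$. There are $r,C$, depending on $A$, such that $\Theta$ and $u_i$ extend holomorphically to complex $(\zeta,v)$ with $|\zeta-\zeta_0|_{H^m}<r$. They are linear in $v$, and
\[
|u_i|_{H^{m_0+2}}\le C|v|_{H^m},\qquad |\Theta-\Theta^0|_{L^\infty_yH^{m_0}_x}\le C\sm|v|_{H^m}.
\]
\end{Lemma}

\begin{proof}
Let $\mathsf P$ be the orthogonal projector onto $\cV(0)$. Then
\[
\Theta=\mathsf Ev-(\mathsf P\cA\mathsf P)^{-1}\mathsf P\cA\mathsf Ev,\qquad u_1=-\big(\PP(h_1+\gamma h_2)\PP\big)^{-1}\PP(h_2v).
\]
The real parts of $\cA$ and of $h_1+\gamma h_2$ are uniformly positive when $\zeta$ is close to $\zeta_0$ in $H^{m_0}$. So these formulas define holomorphic maps into $L^2$, bounded by $C|v|_{L^2}$. Lemma~\ref{L.holo} gives $|u_i|_{H^j}\le C|v|_{H^{m_0+j}}$ for $j\le m_0+2$.

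Let $\Theta'\in\cV(0)$. We apply \eqref{null} with $\Psi=yh_i\tilde u_i$ and obtain
\[
(\cA\Theta^0,\Theta')=\sqrt\gamma\int_{\RR^d}(h_1u_1+h_2u_2)\cdot p_1'^\sharp+\sum_i\int_\cS\big(y\sm\nabla\cdot(h_i\tilde u_i)-b_i\cdot\tilde u_i\big)q_i'.
\]
The first integral vanishes. Since $\Theta-\Theta^0\in\cV(0)$, we get $|\Theta-\Theta^0|_{L^2}\le C\sm|v|_{H^{m_0+1}}$ on a neighbourhood in $\bH^{m_0+1}$. By Lemma~\ref{L.holo}, $\Theta-\Theta^0=O(\sm|v|_{H^m})$ in $L^2_yH^{m_0+1}_x$.

Finally, $\partial_yp_i=\sm\nabla q_i$. The Euler--Lagrange equation gives $\partial_y(\cA_i\Theta_i)_q=-\sm\nabla\cdot(\cA_i\Theta_i)_p$, where the subscripts denote the two components. Hence $p_i-\tilde u_i$ and $(\cA_i\Theta_i)_q$ are $O(\sm|v|_{H^m})$ in $H^1_yH^{m_0}_x\subset L^\infty_yH^{m_0}_x$. Solving for $q_i$ gives the same bound for $q_i$ in $L^\infty_yH^{m_0}_x$.
\end{proof}

\subsection{The Green--Naghdi expansion}\label{S.expansion}

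Consider one layer of depth $h$ and a smooth gradient $p=\nabla\psi$. Define polynomials in $z$ by $\varphi_0=\psi$ and
\[
\partial_z^2\varphi_{j+1}=-\Delta\varphi_j,\qquad \partial_z\varphi_{j+1}|_{z=0}=0,\qquad \varphi_{j+1}|_{z=h}=0 .
\]
Set $G_j[h]p=\int_0^h\nabla\varphi_j\,\dd z$. Then $G_0[h]p=hp$ and $G_1[h]p=\frac13\nabla(h^3\nabla\cdot p)$. By induction, $G_j[h]p$ is linear in $p$ and polynomial in $h$, $p$ and their derivatives, with exactly $2j$ derivatives in each monomial.

Let $\varphi=\sum_{j<N}\mu^j\varphi_j$, so that $\Delta\varphi+\mu^{-1}\partial_z^2\varphi=\mu^{N-1}\Delta\varphi_{N-1}$. Let $\Theta^{\rm app}[p]$ be the potential field of $\theta(x,y)=\varphi(x,yh)$. Its trace is $p$. With $\Psi=\int_0^{yh}\nabla\varphi\,\dd z$, we have
\[
(\cA\Theta^{\rm app})_p=\partial_y\Psi,\qquad (\cA\Theta^{\rm app})_q+\sm\nabla\cdot\Psi=\mu^{N-1/2}\int_0^{yh}\Delta\varphi_{N-1}\,\dd z .
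\]
So \eqref{null} gives, for every potential field $(p',q')$,
\begin{equation}\label{expansion}
\big(\cA\Theta^{\rm app}[p],(p',q')\big)=\sum_{j<N}\mu^j\big(G_j[h]p,\,p'^\sharp\big)+O\big(\mu^{N-1/2}|q'|_{L^2}\big).
\end{equation}
The constant depends on finitely many derivatives of $h$ and $p$, and $h$ may be complex. If $(p',q')$ is itself of the form $\Theta^{\rm app}$, the left-hand side is symmetric. Hence each $G_j[h]$ is symmetric on gradients.

\subsection{The new model}\label{S.new}

For pairs $p=(p_1,p_2)$ and $p'=(p_1',p_2')$ of gradients in $L^2(\RR^d)$, let
\[
\mathfrak b(p,p')=\sum_i\Big((h_ip_i,p_i')+\sum_{j=1}^{N-1}\mu^j\big(G_j[\F h_i]\F p_i,\F p'_i\big)\Big).
\]
We define
\begin{equation}\label{HN}
\cH_N(U)=\min_{p_2-\sqrt\gamma\,p_1=v}\frac12\mathfrak b(p,p)+g\int_{\RR^d}\Big(\frac{\zeta^2}2+\frac{\sqrt{1+\mu|\nabla\F\zeta|^2}-1}{\bo}\Big).
\end{equation}
Let $\mathcal C(\zeta,p)$ be the sum of all the terms in \eqref{HN} that contain $\F$.

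For $|\alpha|\le2N-1$, the symbol $\xi^\alpha/(1+|\xi|^{4N-4})$ has negative order, hence an integrable kernel. Therefore $\partial^\alpha\F$ has norm $O(\mu^{-|\alpha|/4})$ on $L^2$ and on $L^\infty$. Each term of $\mathcal C$ that carries $\mu^j$ has $2j$ derivatives, and $j\geq1$. So, for $\zeta$ bounded in $W^{1,\infty}$ and $p$ bounded in $L^\infty$,
\begin{equation}\label{corr}
|\dd^2\mathcal C(Z,Z')|\le C|Z|_{L^2}\min\big(\mu^{1/2}|Z'|_{L^2},\ \mu^{1/4}|Z'|_{H^{-1}}\big).
\end{equation}
Likewise $\mathfrak b(p,p')=\sum_i(h_ip_i,p'_i)+O(\sm|p|_{L^2}|p'|_{L^2})$. For small $\mu$ the minimizer $p^N$ is therefore unique. It extends holomorphically as in Lemma~\ref{L.ell}, and $p^N_i-\tilde u_i=O(\sm|v|_{L^2})$ in $L^2$. Lemma~\ref{L.holo} then gives
\begin{equation}\label{pN}
|p_i^N-\tilde u_i|_{H^j}\le C(|\zeta|_{H^{m_0+j}})\sm|v|_{H^{m_0+j}}\qquad(j\ge0).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{T.cons}]
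Let $n_1$ be large. We work on a complex neighbourhood in $\bH^{n_1}$ of the states that satisfy \eqref{H1} and $|U|_{n_1}\le M$. The field $\Theta^{\rm app}=(\Theta^{\rm app}[p^N_i])_i$ belongs to $\cV(v)$. The pair $p^\sharp$ of traces of $\Theta$ satisfies the constraint in \eqref{HN}. The two Euler--Lagrange equations thus give
\[
(\cA\Theta,\Theta)=(\cA\Theta^{\rm app},\Theta),\qquad \mathfrak b(p^N,p^N)=\mathfrak b(p^N,p^\sharp).
\]
By Lemma~\ref{L.ell}, $q_i=O(\sm)$. Hence \eqref{expansion} and \eqref{pN} yield
\[
2\cK(U)=\sum_i\sum_{j<N}\mu^j\big(G_j[h_i]p_i^N,p_i^\sharp\big)+O(\mu^N).
\]
The operator $\F-1$ is $O(\mu^{N-1})$ from $H^{j+4N-4}$ to $H^j$, and $\F$ occurs only in terms that carry a factor $\mu$. So the last sum equals $\mathfrak b(p^N,p^\sharp)+O(\mu^N)$. For the same reason the two capillary energies differ by $O(\mu^N)$. We have proved that $\cH-\cH_N=O(\mu^N)$ on the complex neighbourhood.

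By Cauchy's estimates, $\mathcal R=J\,\dd(\cH-\cH_N)$ is holomorphic and $O(\mu^N)$, with values in $\bH^{-n_1-1}$, on a smaller neighbourhood. Moreover $\mathcal R(0)=0$. Lemma~\ref{L.holo} now gives the theorem. It gives slightly more: if $U(t,x)$ satisfies \eqref{H1}, and sufficiently many of its space-time derivatives are $O(\epsilon)$ in $L^2$, then
\begin{equation}\label{residual}
|\partial_t^j\mathcal R(U)|_s\le C\epsilon\mu^N
\end{equation}
for any prescribed $j$ and $s$.
\end{proof}

\section{Preliminary results}\label{S.prelim}

From now on $\cH_*$ denotes either $\cH$ or $\cH_N$. To each of them we attach a space $X$ of perturbations $W=(\eta,w)$, with $w$ a gradient, and two numbers $\beta$ and $\varsigma$:
\[
\begin{array}{llll}
\cH_*=\cH: & |W|_X^2=|\eta|_*^2+|w|^2_{H_\mu^{-1/2}}, & \beta=1+\bo^{1/4}, & \varsigma=2;\\[1mm]
\cH_*=\cH_N: & |W|_X=|W|_0, & \beta=1, & \varsigma=1.
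\end{array}
\]
In the first case $\bo<\infty$ and $|\eta|_*^2=|\eta|_{L^2}^2+\frac\mu\bo|\nabla\eta|_{L^2}^2$. Let $Y$ be the dual of $X$, and let $X^j$, $Y^j$ be the spaces with $j$ more derivatives. Uniformly in the parameters, $\bH^{j+1}\subset X^j\subset\bH^{j-1}$, and $J:Y^{j+\varsigma}\to X^j$ is bounded. We write
\[
L(U)=\dd^2\cH_*(U),\qquad \cU_A=\{U\text{ real}:\ \eqref{H1}\text{ holds and }\beta|U|_m\le A\},\qquad \eta_i=(-1)^i\eta .
\]
For the model, $\mu$ is always assumed small in terms of $A$.

\begin{Lemma}\label{L.Hess}
There are $r,C$, depending on $A$, such that $L(U):X\to Y$ is holomorphic in $U$ and bounded by $C$ on the complex $\bH^m$-neighbourhood of $\cU_A$ of radius $r/\beta$. Consequently, for $U\in\cU_A$ and $j\ge0$,
\begin{equation}\label{multi}
|\dd^{j+2}\cH_*(U)(V_1,\dots,V_j,W,W')|\le C_j\,|W|_X|W'|_X\prod_{l=1}^j\beta|V_l|_m .
\end{equation}
\end{Lemma}

\begin{proof}
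We start with $\cH$. The Hessian of the potential energy is
\[
g(\eta,\eta')+\frac{g\mu}\bo(\mathsf K\nabla\eta,\nabla\eta'),
\]
where the matrix $\mathsf K$ is bounded in $W^{1,\infty}$ and $\mathsf K=1+O(\mu)$.

For the kinetic energy, take real $U$ and smooth $W,W'$. We compute $\cK(U+tW+t'W')$ from \eqref{Kstrip}, with
\[
\Sigma_i=yh_i+t\sigma_i+t'\sigma_i',\qquad \sigma_i=y^{\beta^2}\eta_i,\qquad \sigma_i'=y^{\beta^2}\eta_i' .
\]
For a pair $\dot\Theta$ of potential fields, put $Z=Z(\eta,\dot\Theta)=(\beta^{-1}\partial_y\sigma_i,\ \beta^{-1}\sm\nabla\sigma_i,\ \dot\Theta_i)_i$. We have $\int_0^1|\partial_yy^{\beta^2}|^2\le\beta^2$, $\int_0^1y^{2\beta^2}\le\beta^{-2}$ and $\beta^4\ge\bo$. Hence
\begin{equation}\label{Zbound}
|Z|_{L^2}\le C(|\eta|_*+|\dot\Theta|_{L^2}).
\end{equation}
Let $\mathcal Q$ be the Hessian matrix of $f$ at $(h_i,b_i,\Theta_i)$, with the rows and columns of the variables $(a,b)$ multiplied by $\beta$. Since $f$ is quadratic in $(p,q)$, the entries of $\mathcal Q$ are smooth functions of $(h_i,b_i,\beta\Theta_i)$. By Lemma~\ref{L.ell}, $\mathcal Q$ and $\nabla\mathcal Q$ are bounded on $\cS$. Differentiating the minimum twice gives
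\begin{equation}\label{Hessian}
\dd^2\cK(U)(W,W')=\big(\mathcal QZ(\eta,\dot\Theta),Z(\eta',\dot\Theta')\big).
\end{equation}
Here $\dot\Theta'$ is \emph{any} element of $\cV(w')$, and $\dot\Theta\in\cV(w)$ is determined by
\begin{equation}\label{critical}
\big(\mathcal QZ(\eta,\dot\Theta),Z(0,\Theta'')\big)=0\qquad\text{for all }\Theta''\in\cV(0).
\end{equation}
The $(p,q)$ block of $\mathcal Q$ is $\cA$, so $|\dot\Theta|_{L^2}\le C|W|_X$ by the Lax--Milgram lemma. Both sides of \eqref{Hessian} are holomorphic in $U$. The identity and the bounds therefore persist on the complex neighbourhood, where $\beta|v|_{H^m}$ is still bounded. The choice $\dot\Theta'=\mathsf Ew'$ gives the bound on $L(U)$.

For $\cH_N$, the same differentiation gives
\begin{equation}\label{HessN}
(L(U)W,W')=g(\eta,\eta')+\sum_i\int_{\RR^d}\big(h_i\dot p_i\cdot\dot p_i'+p_i^N\cdot(\eta_i\dot p'_i+\eta_i'\dot p_i)\big)+\dd^2\mathcal C\big((\eta,\dot p),(\eta',\dot p')\big).
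\end{equation}
Here $\dot p'$ is any pair of gradients with $\dot p_2'-\sqrt\gamma\,\dot p_1'=w'$. The pair $\dot p$ is the critical one with $\dot p_2-\sqrt\gamma\,\dot p_1=w$, and $|\dot p|_{L^2}\le C|W|_X$. The bound follows from \eqref{corr} and \eqref{pN}. In both cases, \eqref{multi} is Cauchy's estimate.
\end{proof}

We shall need the leading part of $\mathcal Q$. By Lemma~\ref{L.ell}, $\mathcal Q$ differs by $O(\sm)$ from its value at $(h_i,0,\tilde u_i,0)$. At that point the only nonzero second derivatives of $f$ are $f_{pp}=h_i$, $f_{qq}=1/h_i$, $f_{ap}=\tilde u_i$ and $f_{bq}=-\tilde u_i$. We rewrite the last two contributions by means of \eqref{null}, with $\Psi=\sigma_i\tilde u_i$ and $\Psi=\sigma'_i\tilde u_i$. For arbitrary $\eta,\eta',\dot\Theta,\dot\Theta'$, this gives
\begin{multline}\label{leading}
(\mathcal QZ,Z')=\sum_i\Big(\int_\cS\big(h_i\dot p_i\cdot\dot p_i'+\frac{\dot q_i\dot q_i'}{h_i}\big)+\int_{\RR^d}\tilde u_i\cdot\big(\eta_i\dot p_i'^\sharp+\eta_i'\dot p_i^\sharp\big)\Big)\\
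+O\Big(\sm(|\eta|_*+|\dot\Theta|_{L^2})(|\eta'|_*+|\dot\Theta'|_{L^2})\Big).
\end{multline}

\begin{Remark}\label{R.bo}
Lemma~\ref{L.Hess} and \eqref{leading} hold for $\cH$ with any $\bo\in[1/M,\infty]$, if $\bo$ is replaced by $1$ in the definitions of $X$ and $\beta$. The proof is unchanged. The same is true of Lemma~\ref{L.time} below.
\end{Remark}

For a vector field $\bc(x)$, define
\[
\B_\bc W=(\bc\cdot w,\ \PP(\bc\,\eta)),\qquad \cL_\bc W=-J\B_\bc W=\big(\nabla\cdot(\bc\,\eta),\ \nabla(\bc\cdot w)\big).
\]
The operator $\B_\bc$ is symmetric, and $(\B_\bc W,W)=2\int\eta\,\bc\cdot w$. Multiplication by a Lipschitz function is bounded on $H^{\pm1/2}_\mu$, and $|\eta|_{H_\mu^{1/2}}\le C\beta|\eta|_*$ in the Euler case. Thus, in both cases,
\begin{equation}\label{Bc}
\|\B_\bc\|_{X\to Y}\le C\beta|\bc|_{W^{1,\infty}},\qquad \|\cL_\bc\|_{X\to X^{-1}}\le C|\bc|_{W^{1,\infty}} .
\end{equation}

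\begin{Lemma}\label{L.comm}
For $U\in\cU_A$ and $W\in X^2$, one has $|(L(U)W,\cL_\bc W)|\le C|\bc|_{W^{2,\infty}}|W|_X^2$.
\end{Lemma}

\begin{proof}
The potential energy is handled by an integration by parts. In \eqref{Hessian} with $W'=\cL_\bc W$, we have $\sigma_i'=\nabla\cdot(\bc\,\sigma_i)$. We choose $\dot\Theta_i'=(\nabla(\bc\cdot\dot p_i),\ \bc\cdot\nabla\dot q_i)$, which belongs to $\cV(\nabla(\bc\cdot w))$. Then $Z'=(\bc\cdot\nabla)Z+O(|\bc|_{W^{2,\infty}}|W|_X)$ in $L^2$. Moreover
\[
(\mathcal QZ,(\bc\cdot\nabla)Z)=-\tfrac12\big(\nabla\cdot(\bc\,\mathcal Q)Z,Z\big),
\]
and this proves the claim for $\cH$. In \eqref{HessN} we take $\dot p_i'=\nabla(\bc\cdot\dot p_i)$ and treat the local terms in the same way. The term $\dd^2\mathcal C$ is controlled by the second bound in \eqref{corr}.
\end{proof}

The last lemma of this section converts space derivatives into time derivatives. At a given time, let $[U]_n=\sum_{\varsigma j\le n}|\partial_t^jU|_{X^{n-\varsigma j}}$.

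\begin{Lemma}\label{L.time}
Let $n\ge2m+2$ and $\beta\epsilon\le M$, and assume that all states satisfy \eqref{H1}.
\begin{enumerate}
\item[(i)] The map $\dd\cH_*$ is smooth from $X^n$ to $Y^n$, and it is Lipschitz on bounded sets.
\item[(ii)] If $\partial_tU=J\,\dd\cH_*(U)$ and $|U|_{X^n}\le M\epsilon$, then $[U]_n\le C\epsilon$.
\item[(iii)] Let $\partial_tW=J\big(\dd\cH_*(U^a+W)-\dd\cH_*(U^a)\big)+R$. If $[U^a]_{n+m+1}+[U^a+W]_{n+m+1}\le M\epsilon$, then $[W]_n\le C(|W|_{X^n}+[R]_n)$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Give weight $1$ to $\partial_x$ and weight $\varsigma$ to $\partial_t$. Expand a derivative of $\dd\cH_*(U)$ of weight at most $n$ by the chain rule \eqref{Faa}. In each term, estimate the heaviest factor in $X$ and the other factors in $\bH^m$, using \eqref{multi}. These other factors have weight at most $n/2$, and $n/2+m+1\le n$. Together with $\dd\cH_*(0)=0$, this gives (i). It also gives (ii), by induction on the number of time derivatives. For (iii), write $\partial_tW=J\bar LW+R$ with $\bar L=\int_0^1L(U^a+\tau W)\,\dd\tau$. The derivatives of $\bar L$ of weight at most $n$ are bounded from $X$ to $Y$, and the same induction applies.
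\end{proof}

\section{Linear analysis}\label{S.linear}

In what follows, \emph{the criterion} means \eqref{H3} when $\cH_*=\cH$, and \eqref{H2} when $\cH_*=\cH_N$. For $\bc\in\RR^d$ we write $\bc_1=\sqrt\gamma\,\bc$ and $\bc_2=\bc$.

\subsection{The stability criterion}

\begin{Lemma}\label{L.open}
There is $r=r(A)>0$ with the following property. If $U\in\cU_A$ satisfies the criterion and $\beta|U'-U|_m\le r$, then $U'$ satisfies \eqref{H1} and the criterion with $\kappa/2$.
\end{Lemma}

\begin{proof}
By Lemma~\ref{L.ell} and Cauchy's estimates, $\beta|u_i|\le C$ and $|h_i'-h_i|+\beta|u_i'-u_i|\le Cr$. So $\Gamma(x,k)$ changes by at most $Cr\beta^{-2}(1+k)$. In the Euler case, $1+k\le C\beta^2(1+k^2/\bo)$. For the model, only $k=0$ matters.
\end{proof}

The next lemma removes the wavenumber from \eqref{H3}.

\begin{Lemma}\label{L.profile}
Let $\bo<\infty$, let \eqref{H3} hold at a point $x$, and put $g'=g-\kappa/2$. There are $\bc\in[u_1,u_2]$ and $\Phi_1,\Phi_2\in H^1((0,1);\RR^d)$, with $\Phi_i(0)=0$ and $\Phi_i(1)=\tilde u_i-\bc_i$, such that
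\[
I_1:=\sum_i\frac1{h_i}\int_0^1|\Phi_i'|^2\,\dd y<g',\qquad I_0:=\sum_ih_i\int_0^1|\Phi_i|^2\,\dd y<\frac{g'}\bo .
\]
\end{Lemma}

\begin{proof}
The triples $(\bc,\Phi_1,\Phi_2)$ that satisfy the constraints form a convex set, and $I_0,I_1$ are convex on it. Hence
\[
\mathcal E=\{(a_1,a_0)\in\RR^2:\ a_1>I_1\text{ and }a_0>I_0\text{ for some triple}\}
\]
is open and convex. Suppose that $(g',g'/\bo)\notin\mathcal E$. Then a line separates this point from $\mathcal E$. So there are $\lambda_1,\lambda_0\ge0$, not both zero, such that
\[
\lambda_1I_1+\lambda_0I_0\ge g'(\lambda_1+\lambda_0/\bo)\qquad\text{for every triple.}
\]
Since $\inf I_0=0$, we have $\lambda_1>0$. Put $k^2=\lambda_0/\lambda_1$. For given $\bc$, the sum $I_1+k^2I_0$ is minimized by
\[
\Phi_i=(\tilde u_i-\bc_i)\frac{\sinh(kh_iy)}{\sinh(kh_i)},
\]
and the minimum is $\sum_i|\tilde u_i-\bc_i|^2k\coth(kh_i)$. By \eqref{Gamma}, this gives $\Gamma(x,k)\ge g'(1+k^2/\bo)$, which contradicts \eqref{H3}.
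\end{proof}

\subsection{Coercivity of the energy}

\begin{Proposition}\label{P.coer}
There are $\mu_0,r,c_0,C>0$, depending on $A$, with the following property. Let $\mu\le\mu_0$, and let $U\in\cU_A$ satisfy the criterion. Then there is a vector field $\bc$ with $|\bc|_{W^{3,\infty}}\le C|U|_m$ such that
\[
\big((L(U')-\B_\bc)W,W\big)\ge c_0|W|_X^2\qquad\text{for all real }W\in X\text{ and }U'\text{ with }\beta|U'-U|_m\le r .
\]
\end{Proposition}

\begin{proof}
By \eqref{multi} it is enough to treat $U'=U$.

\emph{The model.} Take $\bc=(\gamma h_2u_1+h_1u_2)/(h_1+\gamma h_2)$, which is the minimizer in \eqref{Gamma} for $k=0$. By \eqref{HessN}, \eqref{corr} and \eqref{pN},
\[
((L-\B_\bc)W,W)=\int\Big(g\eta^2+\sum_i\big(h_i|\dot p_i|^2+2\eta_i(\tilde u_i-\bc_i)\cdot\dot p_i\big)\Big)+O(\sm|W|_X^2).
\]
Since $\sum_i|\tilde u_i-\bc_i|^2/h_i=\Gamma(x,0)\le g-\kappa$, the integrand is uniformly positive definite in $(\eta,\dot p)$. Also $|w|\le|\dot p_1|+|\dot p_2|$, and the result follows.

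\emph{The full Euler system.} Let $\rho>0$ be small. Let $\sum_j\chi_j=1$ be a smooth nonnegative partition of unity, obtained by translating one function along $\rho\mathbb Z^d$. Each $\chi_j$ is supported in a ball of radius $C\rho$ centred at a point $x_j$. Let $(\bc^j,\Phi_1^j,\Phi_2^j)$ be given by Lemma~\ref{L.profile} at $x_j$. We set
\[
\bc=\sum_j\chi_j\bc^j,\qquad \Phi_i(x,y)=\sum_j\chi_j(x)\Phi_i^j(y),\qquad e_i=\tilde u_i-\bc_i-\Phi_i^\sharp=\sum_j\chi_j\big(\tilde u_i-\tilde u_i(x_j)\big).
\]
Then $|\bc|_{W^{3,\infty}}\le C(\rho)|U|_m$. Moreover $\beta|e_i|\le C\rho$, $|\nabla e_i|\le C$ and $\int_0^1|\nabla\Phi_i|^2\,\dd y\le C\rho^{-2}$. Let $I_1(x),I_0(x)$ be computed from $h_i(x)$ and $\Phi_i(x,\cdot)$. On the support of $\chi_j$ we have $|h_i-h_i(x_j)|\le C\rho$. By convexity, for small $\rho$,
\[
I_1(x)\le g-\kappa/4,\qquad I_0(x)\le(g-\kappa/4)/\bo .
\]

Let $\dot\Theta$ be as in \eqref{critical}, and put $\mathcal D=\sum_i\int_\cS(h_i|\dot p_i|^2+\dot q_i^2/h_i)$. By the trace estimate and the bound on $\dot\Theta$, the quantity $\mathcal D+|\eta|_*^2$ is equivalent to $|W|_X^2$. We have $\int\eta\,\bc\cdot w=\sum_i\int\eta_i\bc_i\cdot\dot p_i^\sharp$, so \eqref{leading} gives
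\[
((L-\B_\bc)W,W)=\mathcal D+g|\eta|_*^2+2\sum_i\int_{\RR^d}\eta_i(\Phi_i^\sharp+e_i)\cdot\dot p_i^\sharp+O(\sm|W|_X^2).
\]
By \eqref{null} with $\Psi=\sigma_ie_i$, and by \eqref{Zbound}, the terms that contain $e_i$ are $O((\rho+\sm)|W|_X^2)$. For the other terms we use \eqref{null} with $\Psi=\eta_i\Phi_i$, and then the Cauchy--Schwarz inequality:
\begin{align*}
\Big|\sum_i\int\eta_i\Phi_i^\sharp\cdot\dot p_i^\sharp\Big|
&\le\mathcal D^{1/2}\Big(\int\big(I_1\eta^2+\mu I_0|\nabla\eta|^2\big)\Big)^{1/2}+C\frac{\sm}\rho|W|_X^2\\
&\le(g-\kappa/4)^{1/2}\,\mathcal D^{1/2}|\eta|_*+C\frac{\sm}\rho|W|_X^2 .
\end{align*}
The form $\mathcal D-2(g-\kappa/4)^{1/2}\mathcal D^{1/2}|\eta|_*+g|\eta|_*^2$ is bounded below by a fixed multiple of $\mathcal D+|\eta|_*^2$. We conclude by choosing first $\rho$, and then $\mu_0$, small enough.
\end{proof}

In particular, $L(0)$ is coercive on $X$.

\section{Proof of existence and stability}\label{S.existence}

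\subsection{An a priori estimate}

For $\alpha\in\mathbb N^{1+d}$, let $W_\alpha=\partial^\alpha_{t,x}W$. At a given time, put $\|W\|_l=\sum_{|\alpha|\le l}|W_\alpha|_X$. Given a reference function $U^a$, we consider the equation
\begin{equation}\label{diff}
\partial_tW=J\big(\dd\cH_*(U^a+W)-\dd\cH_*(U^a)\big)-\nu\Delta^2W+R,\qquad 0\le\nu\le\epsilon .
\end{equation}
The viscous term serves only to construct solutions.

\begin{Proposition}\label{P.energy}
Let $l\ge2m+6$, and let $W$ solve \eqref{diff} on an interval on which $\|W\|_{l+4}$ is bounded. Assume that $U^a$ and $U=U^a+W$ satisfy \eqref{H1}, that $U$ satisfies the criterion, and that
\[
\|U^a\|_{l+m+3}+\|W\|_{l-1}\le\min(A_0/\beta,\ A_1\epsilon).
\]
Let $\mu\le\mu_0$, where $\mu_0$ depends only on a bound for $\beta(|U^a|_m+|U|_m)$. Then
\[
\|W(t)\|_l\le C_0\,e^{C_1\beta\epsilon t}\Big(\|W(0)\|_l+\int_0^t\|R\|_l\Big),\qquad C_0=C(A_0),\quad C_1=C(A_0,A_1).
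\]
\end{Proposition}

\begin{proof}
We have $\beta|\partial_tU|_m\le C_1\beta\epsilon$. So on any time interval of length $1/(C_1\beta\epsilon)$, Proposition~\ref{P.coer} provides one time-independent field $\bc$ with
\[
|\bc|_{W^{3,\infty}}\le\min(C_0/\beta,\ C_1\epsilon),\qquad ((L-\B_\bc)V,V)\ge c_0|V|_X^2,\qquad L=L(U(t)).
\]
It is enough to prove the estimate on such an interval. Indeed, iteration then produces a factor $C_0^{1+C_1\beta\epsilon t}$, which has the required form.

\emph{Step 1: the differentiated equations.} Let $1\le|\alpha|\le l$, and define $F_\alpha$ by
\[
\partial^\alpha\big(\dd\cH_*(U)-\dd\cH_*(U^a)\big)=LW_\alpha+F_\alpha .
\]
With $U_\tau=U^a+\tau W$, we have
\[
F_\alpha=\int_0^1\frac{\dd}{\dd\tau}\Big(\partial^\alpha\dd\cH_*(U_\tau)-\tau L(U_\tau)W_\alpha\Big)\dd\tau .
\]
By \eqref{Faa}, the integrand is a sum of terms $\dd^{j+1}\cH_*(U_\tau)(V_1,\dots,V_j,\cdot)$, $j\ge2$, multiplied by powers of $\tau$. Each factor is a derivative of $U^a$ or of $W$, possibly of order zero, and the orders add up to $|\alpha|$. At least one factor involves $W$, and every such factor has order at most $|\alpha|-1$.

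We differentiate these terms at most twice more and apply \eqref{multi}. The highest derivative of $W$ is estimated in $X$, and all the other factors in $\bH^m$. The remaining derivatives of $W$ have order at most $(l+2)/2$, and $(l+2)/2+m+1\le l-1$. The derivatives of $U^a$ have order at most $l+2$. So each factor estimated in $\bH^m$ contributes at most $C\min(A_0,A_1\beta\epsilon)$, and there is at least one of them. We obtain
\begin{equation}\label{Falpha}
|F_\alpha|_Y\le C_0\|W\|_{|\alpha|-1},\qquad |\nabla_{t,x}F_\alpha|_Y\le C_1\beta\epsilon\|W\|_l,\qquad |\Delta F_\alpha|_Y\le C_1S,
\end{equation}
where $S=\sum_{|\alpha'|\le l}|W_{\alpha'}|_{X^1}$.

\emph{Step 2: the energy identity.} Let $\Xi=LW_\alpha+F_\alpha$, so that $\partial_tW_\alpha=J\Xi-\nu\Delta^2W_\alpha+R_\alpha$. Define
\[
E_\alpha=\tfrac12\big((L-\B_\bc)W_\alpha,W_\alpha\big)+(F_\alpha,W_\alpha).
\]
Since $J$ is skew-symmetric, $(\Xi-\B_\bc W_\alpha,J\Xi)=-(\Xi,\cL_\bc W_\alpha)$. Therefore
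\[
\frac{\dd E_\alpha}{\dd t}=\tfrac12((\partial_tL)W_\alpha,W_\alpha)+(\partial_tF_\alpha,W_\alpha)-(\Xi,\cL_\bc W_\alpha)+(\Xi-\B_\bc W_\alpha,\ R_\alpha-\nu\Delta^2W_\alpha).
\]
The first three terms are bounded by $C_1\beta\epsilon\|W\|_l^2$. This follows from \eqref{multi}, \eqref{Falpha}, \eqref{Bc} and Lemma~\ref{L.comm}. The term that contains $R_\alpha$ is bounded by $C_0\|W\|_l\|R\|_l$.

In the viscous term we move one Laplacian to the left. By translation invariance, $[\partial_{x_j},L]=\dd L(U)(\partial_{x_j}U)$, and $[\partial_{x_j},\B_\bc]=\B_{\partial_{x_j}\bc}$. So $[\Delta,L-\B_\bc]$ is bounded from $X^1$ to $Y$, and the viscous term is at most
\[
-\nu c_0|\Delta W_\alpha|_X^2+C_1\nu S\,|\Delta W_\alpha|_X .
\]

For $\alpha=0$ we use $E_0=\frac12(L(0)W,W)$ instead. We have
\[
\partial_tW=JL(0)W+JF_0-\nu\Delta^2W+R,\qquad F_0=\int_0^1(L(U_\tau)-L(0))W\,\dd\tau .
\]
By \eqref{multi}, $|JF_0|_X\le C|F_0|_{Y^2}\le C_1\beta\epsilon\|W\|_2$. Since $L(0)$ is coercive and commutes with $\Delta$, the energy $E_0$ satisfies the same differential inequality as the $E_\alpha$.

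\emph{Step 3: summation.} By \eqref{Falpha}, $E_\alpha\ge\frac{c_0}4|W_\alpha|_X^2-C_0\|W\|_{|\alpha|-1}^2$. So, for a small $\theta>0$ that depends only on $A_0$, the sum $E=\sum_{|\alpha|\le l}\theta^{|\alpha|}E_\alpha$ is equivalent to $\|W\|_l^2$, with constants $C_0$. We have $|V|_{X^1}^2\le|V|_X^2+|V|_X|\Delta V|_X$. Hence the viscous terms add up to at most $C_1\nu\|W\|_l^2$. Thus
\[
\frac{\dd E}{\dd t}\le C_1\beta\epsilon E+C_0E^{1/2}\|R\|_l,
\]
and Gronwall's lemma completes the proof.
\end{proof}

\subsection{Well-posedness results}\label{S.WP}

We first explain how solutions are constructed. Let $l\ge3m+9$, and let $U^a$, $R$ and $W(0)$ be sufficiently regular.

For $\nu>0$, the nonlinearity in \eqref{diff} is locally Lipschitz from $X^l$ to $X^{l-2}$, by Lemma~\ref{L.time}. The semigroup $e^{-\nu t\Delta^2}$ maps $X^{l-2}$ to $X^l$ with norm $O(1+(\nu t)^{-1/2})$. Duhamel's formula therefore gives a local solution $W^\nu$. It can be continued as long as it stays bounded in $X^l$ and $U^a+W^\nu$ stays in a set $\cU_A$ on which Lemma~\ref{L.Hess} applies. The same formula propagates higher regularity, one derivative at a time, so Proposition~\ref{P.energy} can be used. The time derivatives of $W^\nu$ at $t=0$ are polynomials in $\nu$. As $\nu\to0$ they converge to those of the inviscid equation, which are controlled by Lemma~\ref{L.time}.

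Suppose now that, on a fixed interval and for all small $\nu$, we have $\|W^\nu\|_l\le C\epsilon$, and that $U^a+W^\nu$ satisfies \eqref{H1} and the criterion with $\kappa/2$. We apply Proposition~\ref{P.energy} to $W^\nu-W^{\nu'}$. We use the index $l-m-3$, no viscosity, the reference function $U^a+W^{\nu'}$, and the source $\nu'\Delta^2W^{\nu'}-\nu\Delta^2W^\nu$. It shows that $W^\nu$ is a Cauchy family for $\sup_t\|\cdot\|_{l-m-3}$. The limit solves \eqref{diff} with $\nu=0$, and it inherits the bound on $\|\cdot\|_l$.

\begin{proof}[Proof of Theorems~\ref{T.model} and~\ref{T.Euler}]
Take $U^a=0$ and $R=0$. Take $l=s$ for the model. For the Euler system take $l=s+m+4$ and $n$ large.

Assume first that $U^0$ is smooth. By Lemma~\ref{L.time}, $\|W^\nu(0)\|_l\le K\epsilon$ for small $\nu$, where $K$ is uniform. Put $A_0=KM+1$. Let $C_0\ge1$ be the corresponding constant in Proposition~\ref{P.energy}, with $\kappa/2$ in place of $\kappa$, and put $A_1=4C_0K$. As long as $\|W^\nu\|_l\le A_1\epsilon$ and $\beta\epsilon t\le T$, we have
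\[
\beta\|W^\nu(t)-W^\nu(0)\|_{l-1}\le CA_1T .
\]
If $T$ is small, it follows that $\beta\|W^\nu\|_{l-1}\le A_0$. By Lemma~\ref{L.open}, \eqref{H1} and the criterion then hold with $\kappa/2$. Proposition~\ref{P.energy} gives
\[
\|W^\nu\|_l\le C_0e^{C_1T}K\epsilon\le A_1\epsilon/2,
\]
after a further reduction of $T$. By continuity, these bounds hold on all of $[0,T/(\beta\epsilon)]$. Letting $\nu\to0$ gives the solution.

To compare two solutions, we take one of them as $U^a$. We apply Proposition~\ref{P.energy} with the index $l-m-3$, and we bound the initial norm by Lemma~\ref{L.time}(iii). This gives the two Lipschitz estimates. These estimates allow us to pass from smooth data to general data by mollification.

Finally, any solution in $\bH^s$ has $\|\cdot\|_{3m+9}$ bounded, by Lemma~\ref{L.time} and because $s\ge s_0=6m+19$. Suppose that it coincides with the constructed solution up to some time. Then Proposition~\ref{P.energy}, with the index $2m+6$, shows that they coincide slightly longer. This proves uniqueness.
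\end{proof}

\section{Full justification of asymptotic models}\label{S.justif}

\subsection{Convergence}

\begin{proof}[Proof of Theorem~\ref{T.conv}]
Let $l=s+2$, and let $n$ be large.

(i) Since \eqref{H3} implies \eqref{H2}, both solutions exist, by Theorems~\ref{T.model} and~\ref{T.Euler} applied with a large regularity index. By Lemma~\ref{L.time}, as many of their space-time derivatives as we need are $O(\epsilon)$. The difference $W=U-U_N$ solves \eqref{diff} with $\cH_*=\cH$, $U^a=U_N$, $\nu=0$ and $R=\mathcal R(U_N)$. By \eqref{residual} and Lemma~\ref{L.time}(iii), $\|R\|_l+\|W(0)\|_l\le C\epsilon\mu^N$. Proposition~\ref{P.energy} gives
\begin{equation}\label{Wbound}
\|W(t)\|_l\le C\epsilon\mu^N(1+t).
\end{equation}
This is \eqref{error} for $t\ge1$. For $t\le1$ we use $W(0)=0$ and integrate the bound on $|\partial_tW|_s$ contained in \eqref{Wbound}.

(ii) We solve \eqref{diff} with the same $U^a$ and $R$, with $W(0)=0$ and with a small $\nu>0$. Fix a small $r_1>0$. As long as $\|W^\nu\|_l\le r_1\epsilon$, Lemma~\ref{L.open} shows that $U_N+W^\nu$ satisfies \eqref{H1} and \eqref{H3} with $\kappa/2$. So \eqref{Wbound} holds. Its right-hand side is at most $C\epsilon\mu$ on $[0,T_*]$, and this is less than $r_1\epsilon/2$ if $\mu_0$ is small. Hence $W^\nu$ exists on $[0,T_*]$. By Section~\ref{S.WP}, it converges as $\nu\to0$ to some $W$ that satisfies \eqref{Wbound}. Then $U=U_N+W$ solves \eqref{Euler}, and \eqref{error} follows as in (i).

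(iii) We exchange the roles of the two systems. Take $\cH_*=\cH_N$, $U^a=U$, $W=U_N-U$ and $R=-\mathcal R(U)$, where $U_N$ is given by Theorem~\ref{T.model}. The time derivatives of $U$ are controlled by Lemma~\ref{L.time} and Remark~\ref{R.bo}. The argument of (i) then applies.
\end{proof}

\begin{Remark}
The proof of (ii) uses only the bounds on $U_N$ and on its residual in \eqref{Euler}. It therefore justifies any other model whose solutions are bounded, consistent with \eqref{Euler}, and satisfy \eqref{H1} and \eqref{H3}. No stability estimate for that model is required.
\end{Remark}

\subsection{Optimality of the criterion}\label{S.optimal}

We now prove Theorem~\ref{T.sharp}. Suppose first that $\bo<\infty$ and that the strict inequality holds everywhere. The quotient $\Gamma(x,k)/(1+k^2/\bo)$ tends to $0$ as $|x|+k\to\infty$. So \eqref{H3} holds for some $\kappa>0$. Uniform stability then follows from Lemma~\ref{L.open} and from Theorem~\ref{T.Euler}, applied with $\epsilon=1$ for each $s$.

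Suppose next that the reverse strict inequality holds at some point. By Section~\ref{S.Euler}, there is $\bk\ne0$ such that $A_\bk(x)$ has an eigenvalue with positive real part for some $x$. As $|x|\to\infty$, $A_\bk(x)$ tends to the matrix of the rest state, whose spectrum is imaginary. The largest real part $\lambda>0$ of the eigenvalues is therefore attained at some point $x_0$. Let $e_0$ be a corresponding unit eigenvector of $A_\bk(x_0)$. By Schur triangularization,
\begin{equation}\label{semigroup}
|e^{\tau A_\bk(x)}|\le C(1+\tau)e^{\lambda\tau}\qquad(x\in\RR^d,\ \tau\ge0).
\end{equation}

We put $\ell=\sm$, and we use the spaces of Remark~\ref{R.bo}, complexified. A function is called \emph{localized} if its Fourier transform is supported in $\{|\ell\xi-\bk|\le C\ell^{1/2}\}$. On localized functions the norms of $X$, $Y$ and $L^2$ are uniformly equivalent, and $\ell J$ is bounded. We write a localized $W$ as $(\eta,\ell\nabla\omega)$, and we call $(\eta,\omega)$ its coordinates.

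\begin{Lemma}\label{L.symbol}
Let $W=(\eta,\ell\nabla\omega)$ be localized, and let $\omega_1,\omega_2$ be given by the first line of \eqref{frozen}. Put $\mathbf f=\ii\bk\,T_2|\bk|^{-2}\omega_2+u_2\eta$. Then, up to $O(\ell^{1/2}|W|_X)$ in $Y$,
\[
L(U^0)W=\Big(g(1+|\bk|^2/\bo)\eta+\ii\bk\cdot(u_2\omega_2-\gamma u_1\omega_1),\ \PP\mathbf f\Big).
\]
\end{Lemma}

\begin{proof}
Normalize $|W|_X=1$. If $a$ is a product of $\eta$ or $\omega$ by a smooth function with bounded derivatives, then $(\ell\nabla-\ii\bk)a=O(\ell^{1/2})$ in $H^1_\mu$. Put $\tilde\omega_1=\sqrt\gamma\,\omega_1$ and $\tilde\omega_2=\omega_2$, and define
\[
\theta_i=\ell\,\tilde\omega_i\frac{\cosh(|\bk|h_iy)}{\cosh(|\bk|h_i)},\qquad \Psi_i=\ii\bk\,\tilde\omega_i\frac{\sinh(|\bk|h_iy)}{|\bk|\cosh(|\bk|h_i)} .
\]
The potential fields $\Theta^a_i=(p^a_i,q^a_i)$ of the $\theta_i$ form an element of $\cV(\ell\nabla\omega)$. Up to $O(\ell^{1/2})$ in $L^2$, they satisfy $h_ip_i^a=\partial_y\Psi_i$, $q^a_i/h_i=-\ell\nabla\cdot\Psi_i$ and $p_i^{a\sharp}=\ii\bk\tilde\omega_i$. Let $\mathbf f_i=\Psi_i^\sharp+\eta_i\tilde u_i$, so that $\mathbf f_2=\mathbf f$. By \eqref{leading} and \eqref{null},
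\begin{equation}\label{ansatz}
\big(\mathcal QZ(\eta,\Theta^a),Z(\eta',\Theta')\big)=\sum_i\int\big(\mathbf f_i\cdot p_i'^\sharp+\eta_i'\,\ii\bk\cdot\tilde u_i\,\tilde\omega_i\big)+O\big(\ell^{1/2}(|\eta'|_*+|\Theta'|_{L^2})\big).
\end{equation}

If $\eta'=0$ and $\Theta'\in\cV(0)$, the sum equals $\int\PP\mathbf g\cdot p_1'^\sharp$, where $\mathbf g=\mathbf f_1+\sqrt\gamma\,\mathbf f_2$. The first line of \eqref{frozen} gives $\bk\cdot\mathbf g=0$. Hence
\[
|\widehat{\PP\mathbf g}(\xi)|\le\Big|\frac\xi{|\xi|}-\frac\bk{|\bk|}\Big|\,|\hat{\mathbf g}(\xi)|\le C|\ell\xi-\bk|\,|\hat{\mathbf g}(\xi)|,
\]
and $\PP\mathbf g=O(\ell^{1/2})$ in $H^{1/2}_\mu$. So $\Theta^a$ satisfies \eqref{critical} up to $O(\ell^{1/2})$, and therefore $\dot\Theta=\Theta^a+O(\ell^{1/2})$ in $L^2$. The lemma follows from \eqref{Hessian} and \eqref{ansatz} with $\Theta'=\mathsf Ew'$, once the Hessian of the potential energy is added.
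\end{proof}

Assume, for a contradiction, that $U^0$ is uniformly stable. Let $n\ge m$ be as in Definition~\ref{D.stable}(b), and put $L(t)=L(U^\mu(t))$. By (a) and the equation, $\partial_tU^\mu$ is bounded in $\bH^m$. So \eqref{H1} persists with $\kappa/2$, and $L(t)-L(0)=O(\ell^{1/2})$ from $X$ to $Y$ on $[0,\mu^{1/4}]$.

\emph{Step 1: the perturbation.} Choose $\pi_0,\pi_1,\ldots\in C_c^\infty(\RR^d)$, with $\pi_0=1$ near $0$ and $\pi_{j+1}=1$ on the support of $\pi_j$. Put $\Pi_j=\pi_j(\ell^{-1/2}(\ell D-\bk))$. Let $\chi$ satisfy $|\chi|_{L^2}=1$, with $\hat\chi$ smooth and supported in $\{\pi_0=1\}$. Let $W^0$ be the localized function with coordinates
\[
z^0(x)=\ell^{-d/4}\chi\big(\ell^{-1/2}(x-x_0)\big)\,e^{\ii\bk\cdot x/\ell}\,e_0 .
\]
Take $V=\ell^{2n+2}(W^0+\overline{W^0})$, so that $|V|_n\le C\ell^{n+2}$. Set $W=\ell^{-2n-2}(U_V^\mu-U^\mu)$. By (b), by \eqref{multi} and by Taylor's formula,
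\begin{equation}\label{Wlin}
|W|_m\le C\ell^{-n},\qquad \partial_tW=J\big(L(t)W+O_Y(\ell^2)\big).
\end{equation}
For small $\ell$, we have $\Pi_jW(0)=W^0$ for each $j$ used below.

\emph{Step 2: localization.} Let $\mathsf T_a$ denote the translation by $a$. Then $\Pi_j=\int\varphi_j(a)\mathsf T_a\,\dd a$, where $\int|a|^i|\varphi_j|\le C_i\ell^{i/2}$ for all $i$. Moreover $\mathsf T_aL(U^\mu)=L(\mathsf T_aU^\mu)\mathsf T_a$. By (a) and \eqref{multi}, the map $a\mapsto L(\mathsf T_aU^\mu)$ has bounded derivatives of every order. We expand it at $a=0$, with a remainder of order $2n+4$. The operator $\int a^\alpha\varphi_j(a)\mathsf T_a\,\dd a$ is a Fourier multiplier of size $\ell^{|\alpha|/2}$, supported where the symbol of $\Pi_{j+1}$ equals $1$. Using \eqref{Wlin}, we get
\[
\Pi_jL(t)W=L(0)\Pi_jW+O_Y\big(\ell^{1/2}|\Pi_{j+1}W|_X+\ell^2\big).
\]
Apply $\ell J\Pi_{j+1}$ to this identity, and use Lemma~\ref{L.symbol}. The commutator of $\Pi_{j+1}$ with a Lipschitz function is $O(\ell^{1/2})$ on $L^2$. So the coordinates $z_j$ of $\Pi_jW$ satisfy, in the variable $\tau=t/\ell$,
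\begin{equation}\label{zj}
\partial_\tau z_j=A_\bk(x)z_j+O_{L^2}\big(\ell^{1/2}|z_{j+1}|_{L^2}+\ell^2\big),\qquad z_j(0)=z^0 .
\end{equation}

\emph{Step 3: growth.} Let $\tau_*=(n+1)|\log\ell|/\lambda$. For small $\ell$ we have $\ell\tau_*\le\mu^{1/4}$. Put $a_j=\sup_{\tau\le\tau_*}e^{-\lambda\tau}|z_j(\tau)|_{L^2}$. Duhamel's formula and \eqref{semigroup} give
\[
a_j\le C|\log\ell|+\ell^{1/3}a_{j+1}.
\]
By \eqref{Wlin}, $a_{3n+1}\le C\ell^{-n}$. Descending from $j=3n$ to $j=1$, we find $a_1\le C|\log\ell|$. Equation \eqref{zj} with $j=0$ now gives
\[
z_0(\tau_*)=e^{\tau_*A_\bk(x)}z^0+o(e^{\lambda\tau_*})\qquad\text{in }L^2 .
\]
We have $|(A_\bk(x)-A_\bk(x_0))z^0|_{L^2}\le C\ell^{1/2}$. So Duhamel's formula and \eqref{semigroup} allow us to replace $A_\bk(x)$ by $A_\bk(x_0)$, with another error $o(e^{\lambda\tau_*})$. Therefore
\[
|z_0(\tau_*)|_{L^2}\ge\tfrac12e^{\lambda\tau_*}=\tfrac12\ell^{-n-1}.
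\]
This contradicts \eqref{Wlin} as $\ell\to0$, and Theorem~\ref{T.sharp} is proved.\qed

\appendix

\section{Holomorphic maps that commute with translations}\label{S.app}

\begin{Lemma}\label{L.holo}
Let $\cU\subset\bH^j$ be invariant under translations. Let $\mathcal B$ be a Banach space of distributions on which horizontal translations act isometrically. Let $\Phi$ be holomorphic from the complex $r$-neighbourhood of $\cU$ to $\mathcal B$. Assume that $\Phi$ is bounded by $K$ and commutes with translations. Then, on the $r/2$-neighbourhood, $\|\dd^i\Phi\|\le C_iKr^{-i}$ and
\begin{equation}\label{Faa}
\partial^\alpha\Phi(U)=\dd\Phi(U)\,\partial^\alpha U+\sum_{i\ge2}\ \sum_{\substack{\alpha_1+\dots+\alpha_i=\alpha\\ \alpha_1,\dots,\alpha_i\neq0}}c_{\alpha_1,\dots,\alpha_i}\,\dd^i\Phi(U)(\partial^{\alpha_1}U,\dots,\partial^{\alpha_i}U)
\end{equation}
for $\alpha\ne0$ and $U\in\bH^{j+|\alpha|}$, with universal coefficients. In particular,
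\[
|\partial^\alpha\Phi(U)|_{\mathcal B}\le K\,C(r^{-1},|U|_{j+|\alpha|})\,|U|_{j+|\alpha|} .
\]
If $U$ depends on time, \eqref{Faa} also holds for space-time derivatives.
\end{Lemma}

\begin{proof}
The bound on $\dd^i\Phi$ is Cauchy's estimate. The map $a\mapsto\mathsf T_aU$ is of class $C^{|\alpha|}$ with values in $\bH^j$. Formula \eqref{Faa} is the chain rule applied to $\mathsf T_a\Phi(U)=\Phi(\mathsf T_aU)$ at $a=0$.
\end{proof}

When $\Phi$ is linear in $v$, we apply the lemma to $v/|v|_{H^{j+|\alpha|}}$. This gives the bounds proportional to the norm of $v$ that were used in Section~\ref{S.model}.

\end{document}
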